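# Maxwell's count is exact for random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exact generic rigidity rank, in every fixed dimension $d\ge2$, of random graphs with a broad class of degree sequences. This proves three conjectures. Random $2d$-regular graphs are rigid (Krivelevich–Lew–Michaeli). A giant rigid component appears in the random graph process exactly when the $(d+1)$-core reaches Maxwell's edge count (Lew–Nevo–Peled–Raz). Almost every graph with minimum degree at least $d+1$ and Maxwell's number of edges is rigid (Gruda–Peled). We deduce the number of minimally rigid graphs up to a factor $1+o(1)$, and we also settle global rigidity in the regular and supercritical Erdős–Rényi models.

## 1. Introduction

Fix $d\ge2$ and put $D=\binom{d+1}2$. For a graph $G$ and $p:V(G)\to\mathbb R^d$, the rigidity matrix $R(G,p)$ has one row for each edge $xy$, namely the linear form
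$$u\mapsto(p_x-p_y)\cdot(u_x-u_y).$$
Elements of its kernel are *flexes*. Let $r(G)$ be its maximum rank, which is attained for generic $p$. If $G$ has $n\ge d$ vertices and $m$ edges, then Maxwell's bound holds:
$$r(G)\le\min\{m,\ dn-D\}.$$

The graph is *independent* if $r(G)=m$, *rigid* if $r(G)=dn-D$, and *minimally rigid* if both hold. Smaller graphs are rigid when complete. A graph is *globally rigid* if its edge lengths determine a generic placement up to isometry. No combinatorial characterization of rigidity is known for $d\ge3$.

The *core* of a graph is its largest subgraph of minimum degree at least $d+1$. The *extended core* is obtained from the core by repeatedly adding vertices with at least $d$ neighbours in the current set.

Write $\pi_i(\lambda)=\mathbb P(\mathrm{Poi}(\lambda)\ge i)$, and let $X_\lambda$ be $\mathrm{Poi}(\lambda)$ conditioned to be at least $d+1$. Define $\lambda_*$, $c_d$ and $\kappa_d$ by
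$$\mathbb EX_{\lambda_*}=2d,\qquad c_d=\frac{\lambda_*}{\pi_d(\lambda_*)},\qquad \kappa_d=\frac{e^{-\lambda_*/2}}{d!\,(1-\lambda_*/(2d))}.$$
Let $\lambda(c)$ be the largest solution of $\lambda=c\pi_d(\lambda)$. "A.a.s." means with probability tending to $1$.

### Previous results

**Enumeration.** Gruda and Peled [GP] showed that there are $(\kappa_d+o(1))^nn^{dn}$ minimally rigid graphs on $[n]$. They proved that a uniform graph with $dn-D$ edges and minimum degree at least $d+1$ is rigid with probability $e^{-o(n)}$. They conjectured that this probability tends to $1$.

**Regular graphs.** Krivelevich, Lew and Michaeli [KLM1] conjectured that the random $k$-regular graph is a.a.s. rigid for $k\ge2d$. This was known for $d=2$ [JSS] and for $k\ge501d$ [KLM2]. Peled [P] proved that the rank is $dn-o(n)$.

**The giant component.** Lew, Nevo, Peled and Raz [LNPR] conjectured that for $c>c_d$ the extended core of $G(N,c/N)$ is a.a.s. its unique giant rigid component. They also proposed a hitting-time version, and conjectured that the core is a.a.s. globally rigid.

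The rigidity transition was known for $d=2$ [KMT, BLM]. For $d\ge3$, a giant rigid subgraph was known only for large $c$ [KLM2]. Peled [P] proved independence for $c<c_d$. For $c>c_d$ he found the rank up to $o(N)$ and a giant clique in the matroid closure. As he notes, this does not give a rigid subgraph.

### New results

For an integer random variable $X\ge d+1$ with mean $\mu$, put
$$\theta=\frac{d(d+1)\,\mathbb P(X=d+1)}{\mu},\qquad \Phi(x)=\mathbb E\min\{\mathrm{Bin}(X,x),d\}+\frac\mu2(1-x)^2 .$$
Call $X$ *admissible* if

* $\theta<1$;
* $\Phi(x)>\min\{\mu/2,d\}$ for $0<x<1$;
* $\mathbb P(d+2\le X\le2d)>0$.

**Theorem 1.** Let $X$ be admissible and $K$ fixed. For each $n$, take degrees $k_1,\dots,k_n\ge d+1$ with sum $2m$ and $\sum_v2^{k_v}\le Kn$, whose empirical law tends to that of $X$. With probability $1-O(n^{-1/5})$, a uniform graph $G$ with these degrees satisfies
$$r(G)=\min\{m,\ dn-D\}.$$

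**Theorem 2.** For fixed $k\ge2d$, the random $k$-regular graph is a.a.s. rigid and globally rigid.

For $k<2d$ there are too few edges, so this is best possible.

**Theorem 3.** A uniform graph on $[n]$ with $dn-D$ edges and minimum degree at least $d+1$ is a.a.s. minimally rigid. The number of minimally rigid graphs on $[n]$ is
$$(1+o(1))\,\frac{\lambda_*^{D}}{\sqrt{\pi\lambda_*}}\exp\Big(-\frac{3d^2}4-\frac{\lambda_*}2-\frac{\lambda_*^2}{16}\Big)\,\kappa_d^{\,n}\;n^{dn-D-1/2}.$$

**Theorem 4.**

(a) In the random graph process $(G_M)$ on $N$ vertices, let $\tau$ be the first time at which the core $C$ is nonempty and $e(C)\ge d\,v(C)-D$. A.a.s. $\tau=(c_d/2+o(1))N$, the graph $G_{\tau-1}$ has no rigid subgraph on more than three vertices, and the core of $G_\tau$ is minimally rigid and has linear size.

(b) In $G_\tau$, and in $G(N,c/N)$ for fixed $c>c_d$, a.a.s. the core and the extended core are rigid, and the latter contains every rigid subgraph on more than three vertices.

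(c) Fix $c>c_d$, and let $\theta\in(0,1)$ be the parameter of $X_{\lambda(c)}$. The probability that the core of $G(N,c/N)$ is globally rigid tends to
$$\sqrt{1-\theta}\;e^{\theta/2+\theta^2/4}<1 .$$
A.a.s. some globally rigid subgraph contains all but $o(N)$ vertices of the core.

Thus the global rigidity conjecture of [LNPR] is false as stated, but it predicts the correct threshold.

### Method

The standard obstacle in higher dimensions is X-replacement, in which two disjoint edges are rerouted through a new vertex of degree $d+2$. Whether it preserves rigidity is open for $d=3$, and it can fail for $d=4$ (see [CJT, GSS]).

We show that it works for *almost every* choice of edges. If a random graph is both dependent and flexible, a random replacement even gains an extra unit of rank with probability bounded away from zero. Building the last $\Theta(n)$ vertices of the graph in this way removes a rank defect of size $o(n)$.

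Our coincident placements are in the spirit of Whiteley's vertex splitting [Wh]. Removing a corank by a drift argument is familiar from random matrix theory [CTV, FKSS]. The initial $o(n)$ estimate is Peled's [P], following [BLS]; we include a proof in the form we need.

## 2. Preliminaries

The notation $\tilde O$ hides powers of $\log n$. Put
$$s(G)=e(G)-r(G),\qquad f(G)=d\,v(G)-D-r(G).$$
An edge $e$ is *stressed* if $r(G-e)=r(G)$. A pair $xy$ is *linked* if $r(G+xy)=r(G)$. A vertex set is *linked* if all its pairs are. A graph is rigid exactly when its vertex set is linked. We use two standard facts [GSS].

**(R1)** If $\deg v\le d$, then $r(G)=r(G-v)+\deg v$. Hence circuits of the rigidity matroid have minimum degree at least $d+1$. Adding a vertex of degree $d$ does not change $s$, $f$, the stressed edges, or the linked pairs of old vertices.

**(R2)** If $A$ is linked and $x$ is linked to $d$ vertices of $A$, then $A\cup\{x\}$ is linked.

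In the *configuration model*, vertex $v$ has $k_v$ half-edges and the half-edges are paired uniformly. For a multigraph, $r,s,f$ refer to the underlying simple graph. Let $Z$ be the set of vertices incident with a loop or a multiple edge, and let $z=|Z|$.

We use the following standard facts [H, Wo]. Conditioned on being simple, the model is uniform. Under the degree assumptions of Theorem 1, degrees are at most $2\log n$ for large $n$, $\mathbb Ez=O(1)$, and
$$\mathbb P(\text{simple})\to e^{-\nu/2-\nu^2/4},\qquad \nu=\mathbb EX(X-1)/\mu. \tag{1}$$
The local limit is the Galton–Watson tree whose root has $X$ children and whose other vertices have $\hat X$ children, where $\mathbb P(\hat X=i-1)=i\,\mathbb P(X=i)/\mu$.

To *splice* two half-edges $h,h'$, remove them and pair their former partners. If they were paired with each other, just remove them. An *inverse splice* either pairs $h$ with $h'$, or chooses an existing oriented pair $(x,y)$ and replaces it by $xh$ and $yh'$. Splicing a uniform pairing gives a uniform pairing, and the option that undoes the splice is uniform and independent of the result.

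## 3. Random extensions

Let $1\le j\le d$. Let $a_1,\dots,a_j,b_1,\dots,b_d$ be distinct vertices of a graph $H$, with $a_ib_i\in E(H)$ for $i\le j$. The associated *$j$-extension* $H'$ deletes these $j$ edges and adds a vertex $v$ adjacent to all the $a_i$ and $b_i$. It adds one vertex and increases the edge count by $d$.

**Lemma 5.** Suppose that $p_{a_1}=\dots=p_{a_j}=q$ and that the vectors $\ell_i=p_{b_i}-q$ $(i\le d)$ are linearly independent. Then
$$r(H')\ge d+\operatorname{rank}R(H,p).$$
If $j\ge2$, then also
$$r(H')\ge d+\operatorname{rank}R(H-a_1b_1+a_1b_2,\,p).$$

*Proof.* Place $v$ at $q$ and move $a_i$ to $q+tw_i$, for arbitrary vectors $w_i$. Divide the row of $va_i$ by $t$ and let $t\to0$. The limit matrix has rank at most $r(H')$. Its rows are those of the undeleted edges of $H$ at $p$, together with
$$A_i=w_i\cdot(u_{a_i}-u_v)\quad(i\le j),\qquad B_i=\ell_i\cdot(u_{b_i}-u_v)\quad(i\le d).$$
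The $B_i$ have rank $d$ on the columns of $v$. If $w_i=\ell_i$, then $B_i-A_i$ is the row of $a_ib_i$. This gives the first bound. If instead $w_1=\ell_2$, then $B_2-A_1$ is the row of $a_1b_2$. This gives the second. ∎

The case $j=1$ is the classical fact that $1$-extensions preserve rigidity. The next lemma shows that most coincidences cost no rank.

**Lemma 6.** Let $\xi,\xi_1,\xi_2,\dots$ be disjoint $h$-tuples of variables. Let $F$ be a nonzero real polynomial, possibly involving further variables, of degree at most $\Delta$ in $\xi$. Then the substitution $\xi=\xi_i$ makes $F$ identically zero for fewer than $\binom{\Delta+h}h$ indices $i$.

*Proof.* Write $F=\sum_{|\alpha|\le\Delta}F_\alpha\xi^\alpha$, with coefficients not involving $\xi$. If there were $\binom{\Delta+h}{h}$ such indices, the square matrix $(\xi_i^\alpha)$ would annihilate $(F_\alpha)$. Its determinant is a nonzero polynomial, because monomials are linearly independent functions. Hence $F=0$, a contradiction. ∎

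Every minor of $R(H,p)$ has degree at most $\deg x$ in $p_x$. So when degrees are $O(\log n)$, Lemma 6 leaves only $\tilde O(1)$ exceptions.

**Proposition 7.** Fix $2\le j\le d$ and $K,\delta>0$. Let $H$ have at most $n$ vertices, between $n$ and $Kn$ edges, and maximum degree at most $2\log n$. Fix distinct vertices $b_{j+1},\dots,b_d$. Choose oriented edges $(a_i,b_i)$, $i\le j$, independently and uniformly.

(a) With probability $1-\tilde O(1/n)$, the extension $H'$ is defined and $r(H')\ge r(H)+d$.

(b) Suppose that $H$ has at least $\delta n$ stressed edges, and that every linked set omits at least $\delta n$ vertices of degree at least $d$. Then $H'$ is defined and $r(H')\ge r(H)+d+1$ with probability at least $\delta^2/(8K^2)-o(1)$.

*Proof.* Put $r=r(H)$. The chosen vertices are distinct with probability $1-\tilde O(1/n)$.

(a) Take a nonzero $r\times r$ minor of $R(H,p)$. Substitute $p_{a_1}=p_{a_2}$, then $p_{a_2}=p_{a_3}$, and so on. At each step the polynomial has degree $O(\log n)$ in the tuple being replaced. By Lemma 6, only $\tilde O(1)$ choices of the next oriented edge make it zero. If it stays nonzero, apply Lemma 5 with $p$ generic subject to these coincidences.

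(b) Call distinct vertices $a,x$ *locked* if, for every $p$ with $p_a=p_x$, the matrix obtained by appending the $d$ rows $u_a-u_x$ to $R(H,p)$ has rank at most $r$. Let $\Sigma$ be the set of stressed edges, each taken in both orientations. Call $x$ *tame* if $a,x$ are locked for at least two thirds of the pairs $(a,b)\in\Sigma$.

*Claim: the tame vertices form a linked set.* Suppose that $x,y$ are tame and not linked. Take a nonzero minor $F$ of $R(H+xy,p)$ of order $r+1$. For at least a third of the pairs $(a,b)\in\Sigma$, both $a,x$ and $b,y$ are locked. These edges contain a matching of size $\Omega(n/\log n)$ avoiding $x$ and $y$.

Apply Lemma 6 to $\xi=(p_x,p_y)$. For some edge $(a,b)$ of the matching, there is a $p$ with $p_x=p_a$, $p_y=p_b$ and $F(p)\ne0$. Then $R(H,p)$ has rank $r$, and the row of $xy$ lies outside its row space. But locking puts the rows $u_a-u_x$ and $u_b-u_y$ in that row space, and modulo these the row of $xy$ equals the row of $ab$. This contradiction proves the claim.

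Consequently at least $\delta n$ vertices of degree at least $d$ are not tame. Consider triples $(a,b,x)$ with $(a,b)\in\Sigma$, $\deg x\ge d$, and $a,x$ not locked. There are at least $\frac23\delta^2n^2$ of them.

For each $(a,b)$, discard those $x$ that are equal or adjacent to $a$ or $b$. Also fix a nonzero minor of $R(H-ab,p)$ of order $r$, and discard those $x$ for which $p_a=p_x$ makes it zero. By Lemma 6 we discard $\tilde O(n)$ triples in total, so at least $\delta^2n^2/2$ remain.

Take a remaining triple, and let $p$ be generic subject to $p_a=p_x$. Both $R(H-ab,p)$ and $R(H,p)$ have rank $r$. Since $a,x$ are not locked, $(H,p)$ has a flex $u$ with $u_a\ne u_x$. The edge directions at $x$ span $\mathbb R^d$, so some neighbour $y$ of $x$ satisfies
$$0\ne(p_x-p_y)\cdot(u_a-u_x)=(p_a-p_y)\cdot(u_a-u_y).$$
Thus $R(H-ab+ay,p)$ has rank $r+1$.

With probability at least $\delta^2/(8K^2)$, the quadruple $(a_1,b_1,a_2,b_2)$ is such an $(a,b,x,y)$. As in (a), making $a_3,\dots,a_j$ coincide with $a_1,a_2$ preserves the rank $r+1$ with probability $1-\tilde O(1/n)$. The second bound of Lemma 5 finishes the proof. ∎

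## 4. Properties of the configuration model

Fix $X$ and $K$ as in Theorem 1. Choose $\eta>0$ with $\theta\le1-3\eta$, and $k\in[d+2,2d]$ with $\mathbb P(X=k)>0$. Differentiation gives
$$\Phi'(x)=\mu(x-g(x)),\qquad g(x)=\mathbb P(\mathrm{Bin}(\hat X,x)\ge d).$$
Therefore
$$\Phi(0)=\frac\mu2,\quad\Phi(1)=d,\quad\Phi'(0)=\Phi'(1)=0,\quad\Phi''(0)=\mu,\quad\Phi''(1)=\mu(1-\theta). \tag{2}$$

Let $\mathcal D$ be the compact set of laws of integer variables $X'\ge d+1$ that satisfy $\mathbb E2^{X'}\le2K$ and lie within total variation distance $\beta$ of $X$. As $\beta\to0$, the functions $\Phi_{X'}$ converge uniformly to $\Phi$ in $C^2[0,1]$. Use (2) near the endpoints and admissibility elsewhere. We can then fix $\beta$ so that every $X'\in\mathcal D$ satisfies
$$\min\Phi_{X'}=\min\{\mathbb EX'/2,\,d\},\qquad\theta_{X'}\le1-2\eta,\qquad\mathbb P(X'=k)>0.$$

In Lemmas 8 and 9, $G$ is a configuration multigraph with $n$ vertices and $m$ edges whose empirical degree law lies in $\mathcal D$. The estimates are uniform.

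**Lemma 8** (after Peled [P]). For fixed $\delta>0$, we have $r(G)\ge\min\{m,dn\}-\delta n$ with probability $1-e^{-\Omega(n)}$.

*Proof.* A switching changes $r$ by at most $2$. By the martingale inequality for pairings [Wo, Theorem 2.19], it suffices to bound $\mathbb Er$. By compactness we may assume that the degree law converges. We denote its limit by $X$ within this proof, and show that $\mathbb Er\ge n\min\Phi-o(n)$.

Give the vertices independent Gaussian positions. For a vertex $v$ of a finite graph, let $\Pi_v$ be the $(v,v)$ block of the orthogonal projection onto the flex space. Then
$$y^{T}\Pi_v^{-1}y=\min\{\|u\|^2: u\text{ is a flex},\ u_v=y\}. \tag{3}$$
So passing to a subgraph containing $v$ can only increase $\Pi_v$. For an infinite rooted tree, define $\Pi$ as the decreasing limit over its truncations at finite depth. Since $r=\sum_v(d-\operatorname{tr}\Pi_v)$, local convergence gives
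$$\liminf\mathbb Er/n\ge\mathbb E(d-\operatorname{tr}\Pi_o),$$
where $o$ is the root of the limit tree.

For a child $w$ of $o$, delete the edge $ow$. Let $\Pi^{(w)}$ and $\Pi_{(w)}$ be the matrices of the two resulting trees, rooted at $o$ and $w$ respectively. Put
$$\ell_w=p_o-p_w,\qquad a_w=\ell_w^T\Pi^{(w)}\ell_w,\qquad b_w=\ell_w^T\Pi_{(w)}\ell_w.$$
At finite depth, (3) and the Sherman–Morrison formula give
$$\Pi_o^{-1}=I+\sum_w\frac{\ell_w\ell_w^T}{b_w},\qquad d-\operatorname{tr}\Pi_o=\sum_w\frac{\ell_w^T\Pi_o\ell_w}{b_w}=\sum_w\frac{a_w}{a_w+b_w}.$$
In the limit, let $J$ be the number of children with $b_w=0$. We claim that
$$d-\operatorname{tr}\Pi_o\ge\min\{J,d\}+\sum_{w:\ a_w,b_w>0}\frac{a_w}{a_w+b_w}. \tag{4}$$

Any $d$ of the $\ell_w$ are linearly independent. If $J\ge d$, then $\Pi_o=0$, and $a_w=0$ whenever $b_w>0$. This proves (4) in that case.

If $J<d$ and $b_w=0$, choose $y$ with $\ell_w\cdot y\ne0$ that is orthogonal to the other $J-1$ such directions. Then $y^T(\Pi^{(w)})^{-1}y$ stays bounded as the depth grows. By Cauchy–Schwarz, $a_w>0$ in the limit, so the term of $w$ tends to $1$. This proves (4).

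Let $x=\mathbb P(\Pi_{(w)}=0)$. Since $p_o$ is independent of the branch at $w$, almost surely $b_w=0$ exactly when $\Pi_{(w)}=0$. Thus $J\sim\mathrm{Bin}(X,x)$. After size-biasing, the two sides of $ow$ are independent and identically distributed. By symmetry, the sum in (4) has mean $\mu(1-x)^2/2$. So the right side of (4) has mean $\Phi(x)$. ∎

For a small constant $\varepsilon>0$, call an $n$-vertex multigraph of minimum degree at least $d+1$ *good* if the following hold. Here $e(S)$ counts edges inside $S$, including loops and multiplicities.

* **(G1)** $e(S)<5|S|/4$ whenever $0<|S|\le\varepsilon n$.
* **(G2)** $e(S)\le|S|$ whenever $|S|\le\varepsilon n$ and all but at most two vertices of $S$ have at most $d-1$ edges leaving $S$.
* **(G3)** $z\le n/\log^2n$.

**Lemma 9.** If $\varepsilon$ is small enough, then $G$ is good with probability $1-\tilde O(1/n)$.

*Proof.* Markov's inequality gives (G3). A given set of $2t$ half-edges is paired within itself with probability at most $t!/(m-t)^t$. Note that $m\ge3n/2$.

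For (G1), put $i=|S|$ and $t=\lceil5i/4\rceil\le2i$. There are at most $(2Kn)^i/i!$ choices of $S$ and a subset of its half-edges. The failure probability is at most
$$\sum_{i\le\varepsilon n}(4eK)^i(2i/n)^{\lceil i/4\rceil}=O(1/n).$$

For (G2), we may now assume that $i<t=e(S)\le2i$. Choose the half-edges of the edges inside $S$. Give the choice of a vertex and $h$ of its half-edges the weight $\zeta^{h-2}$, where $\zeta>0$ is a small constant.

At a non-exceptional vertex we have $h\ge2$, with equality only if the degree is $d+1$. If there are $n_{d+1}$ vertices of this degree, the non-exceptional choices have total weight at most
$$\tbinom{d+1}2n_{d+1}+2Kn\zeta\le(1-2\eta)m+2Kn\zeta\le(1-\eta)m.$$
The exceptional choices have total weight $O(m)$. Each complete choice has weight $\zeta^{2(t-i)}$. For small $\varepsilon$, the expected number of violations with parameters $i,t$ is therefore at most
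$$O(i^2)\,\frac{((1-\eta)m)^i}{i!\,\zeta^{2(t-i)}}\cdot\frac{t!}{(m-t)^t}\le O(i^2)\,(1-\eta/2)^i\Big(\frac{2i}{\zeta^2n}\Big)^{t-i}.$$
The sum over $i\le\varepsilon n$ and $t>i$ is $O(1/n)$. ∎

Call a cycle *thin* if all its vertices have degree $d+1$.

**Lemma 10.** Let $G$ be good, with $n$ large, and let $W$ be empty or a single vertex $w$. Let $G'$ be a graph on $V(G)\setminus W$ containing the underlying simple graph of $G-W$. Let $A$ be a maximal linked set of $G'$, with $Z(G)\subseteq A$ and $|A|\ge(1-\varepsilon/2)n$. Put $S=V(G')\setminus A$.

If $S\ne\emptyset$, then $W=\{w\}$ and one of the following holds:

(i) $G$ has a thin cycle;

(ii) $G[S\cup\{w\}]$ is a cycle, and in $G$ each vertex of $S$ has degree $d+1$ and has $d-1$ neighbours in $A$.

*Proof.* Neighbours and degrees refer to $G$. By (R2), each vertex of $S$ has at most $d-1$ edges to $A$.

*Claim: $S$ contains no cycle $v_1\dots v_h$ in which each $v_i$ has $d-1$ neighbours in $A$.* Suppose it does, and call these neighbour sets $P_i$. We have $h\ge3$, since $S$ avoids $Z$. The $P_i$ are not all equal, since four vertices would then span five edges, contrary to (G1). So we may assume there is $x\in P_h\setminus P_1$.

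Start with the complete graph on $A$. Join $v_1$ to $P_1\cup\{x\}$, and join $v_i$ to $P_i\cup\{v_{i-1}\}$ for $1<i<h$. Then add $v_h$ by a $1$-extension on $v_1x$, with neighbours $P_h\cup\{v_1,v_{h-1}\}$. The result is rigid, and all its edges are linked in $G'$. This contradicts the maximality of $A$ and proves the claim.

Let $F=G[S\cup W]$. Each vertex of $S$ has degree at least $2$ in $F$. Equality forces it to have degree $d+1$ in $G$ and $d-1$ neighbours in $A$. By (G2), each component of $F$ has at most one cycle. A component meeting $S$ is therefore either a cycle, or a cycle with a pendant path ending at $w$.

The claim excludes a cycle component avoiding $w$. In the pendant-path case, the claim forces the branch vertex to have at most $d-2$ neighbours in $A$. That vertex then has degree $d+1$, which gives (i). The only remaining case is (ii). ∎

Define the *defect*
$$Y(G)=\max\{0,\ \min\{s(G),\,f(G)-dz(G)\}\}.$$

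**Corollary 11.** Let $G$ be good, with $n$ large, and suppose that $Y(G)>0$. Then $G$ has at least $\varepsilon n$ stressed edges, and every linked set omits at least $\varepsilon n/3$ vertices outside $Z$.

*Proof.* Since $s>0$ there is a circuit. By (R1) and (G1), it has more than $\varepsilon n$ edges.

Suppose that a linked set omits at most $\varepsilon n/2$ vertices. Join each vertex of $Z$ to $d$ of its members. By (R2) and Lemma 10 with $W=\emptyset$, the resulting graph is rigid. So $f\le dz$, a contradiction. Now use (G3). ∎

## 5. Proof of Theorem 1

Let $G_0$ be the configuration multigraph. By (1), it suffices to show that $\mathbb P(Y(G_0)>0)=O(n^{-1/5})$. Put $j=k-d\in[2,d]$ and $T=\lfloor\gamma n\rfloor$, where $\gamma>0$ is a small constant.

### Dismantling the graph

For $0\le t<T$, round $t$ turns $G_t$ into $G_{t+1}$. All choices follow a fixed ordering of vertices and half-edges.

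1. Take the first vertex $v$ of degree $k$ and splice $j$ pairs of its half-edges, without revealing their partners. This leaves $d-j$ half-edges at $v$.
2. While some vertex has degree at most $d$, take one, starting with $v$. Reveal the partners of its half-edges one at a time, deleting each revealed edge. Then delete the vertex.

The *record* is the list of revealed pairs. It determines which half-edges are present at every stage. Given the record so far, the current pairing is uniform.

Abort if the total number of reveals reaches $\lceil2dT/\eta\rceil$. Choose $\gamma$ small enough that, before this happens:

* every $G_t$ has at least $0.9n$ vertices and has its degree law in $\mathcal D$;
* each reveal hits a vertex of current degree $d+1$ with conditional probability at most $(1-\eta)/d$.

Only such hits create new vertices to delete, and each creates $d$ half-edges to process. So a round with at least $i$ reveals needs at least $i/d-1$ hits among its first $i$ reveals. A total of $i$ reveals needs at least $i/d-T$ hits.

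By Chernoff's bound, with probability $1-e^{-\Omega(\log^2n)}$ there is no abort and every round has at most $\log^2n$ reveals. Call such a record *regular*. All events below are intersected with this event. Writing $Y_t=Y(G_t)$, we then have
$$|Y_t-Y_{t+1}|=O(\log^2n). \tag{5}$$

Call a round *clean* if its revealed partners lie at distinct vertices, all different from $v$. This depends only on the record. A given round is unclean with probability $\tilde O(1/n)$. In a clean round, every deleted vertex other than $v$ is hit exactly once. When it is deleted, it therefore has exactly $d$ edges, going to distinct other vertices.

### Rebuilding the graph

Condition on a regular record. The initial pairings with this record correspond bijectively to a choice of $G_T$ together with one option for each inverse splice. These choices are therefore independent and uniform. Expose $G_T,G_{T-1},\dots,G_0$ in this order.

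To reverse a clean round, we first add vertices of degree $d$ to $G_{t+1}$, obtaining a multigraph $H$. This preserves $s$, $f$ and $Z$. We then join $v$ to prescribed distinct vertices $b_{j+1},\dots,b_d$, and perform $j$ uniform inverse splices.

Except with probability $O((z(H)+1)\log n/n)$, these inverse splices use disjoint edges avoiding $Z(H)$ and the prescribed vertices. They then perform a $j$-extension that leaves $Z$ unchanged. Up to the same error in total variation, this is the random extension of Proposition 7, applied to the underlying simple graph of $H$.

A rank increase of at least $d$ does not increase $s$ or $f$. An increase of at least $d+1$ decreases both. This has two consequences.

First, call round $t$ *bad* if it is unclean, or $G_{t+1}$ is not good, or $Y_t>Y_{t+1}$. Without conditioning on the record, Proposition 7(a), Lemma 9 and $\mathbb Ez=O(1)$ give
$$\mathbb P(\text{round $t$ is bad})=\tilde O(1/n). \tag{6}$$

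Second, call round $t$ *wasted* if it is clean, $G_{t+1}$ is good, and $Y_t\ge Y_{t+1}>0$. When the round is clean, $G_{t+1}$ is good and $Y_{t+1}>0$, Corollary 11 and (R1) show that $H$ satisfies the hypotheses of Proposition 7(b). So there is a constant $\rho>0$ such that, given the record and $G_T,\dots,G_{t+1}$, round $t$ is not wasted with probability at least $\rho$.

### The defect reaches zero

By (6), Markov's inequality, Chernoff's bound and Lemma 8, the following all hold with probability $1-O(n^{-1/5})$:

* no round $t<\sqrt n$ is bad, and at most $n^{1/4}$ rounds are bad;
* for every $L\in[\sqrt n,T]$, at least $\rho L/2$ of the rounds $t<L$ are not wasted;
* $Y_T\le\rho T/4$.

Suppose that these hold and that $Y_0>0$. Let $L\le T$ be maximal with $Y_0,\dots,Y_L>0$. The first property gives $L\ge\sqrt n$. Also $Y_L\le\rho L/4$: this follows from the third property if $L=T$, and from (5) otherwise.

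Each round $t<L$ that is neither bad nor wasted has $Y_t\le Y_{t+1}-1$. Hence
$$Y_0\le\frac{\rho L}4-\frac{\rho L}2+O(n^{1/4}\log^2n)<0,$$
a contradiction. This proves Theorem 1. ∎

## 6. Rigid cores and the giant component

**Lemma 12.** The constant $2d$ is admissible, and so is $X_\lambda$ for every $\lambda\ge\lambda_*$.

*Proof.* For the constant $2d$ we have $\theta=0$. For $X_\lambda$ we have $\theta=d\,\mathbb P(\mathrm{Poi}(\lambda)=d)/\pi_d(\lambda)$, which decreases in $\lambda$. The Poisson recurrence gives $\mu=\lambda+\mu\theta/d$ and $\nu=\lambda+\theta$. At $\lambda_*$, therefore,
$$\theta=d-\lambda_*/2,\qquad\nu=d+\lambda_*/2,\qquad\operatorname{Var}X_{\lambda_*}=2d(1-\theta). \tag{7}$$
The variance is positive, so $\theta<1$.

In the two cases, $g'(x)$ is proportional to $x^{d-1}(1-x)^{d-1}$ and to $x^{d-1}e^{-\lambda x}$ respectively. Both are strictly log-concave, so $\Phi''$ has at most two zeros in $(0,1)$. By (2) and Rolle's theorem, $\Phi$ has at most one critical point in $(0,1)$. Both endpoints are strict local minima, so that critical point is the maximum. The minimum is thus attained only at endpoints. The third condition of admissibility is clear. ∎

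Consider a uniform graph with $n$ vertices, $m$ edges and minimum degree at least $d+1$, where $2m/n\to\mathbb EX_\lambda$. The number of graphs with degrees $(k_v)$ is
$$\frac{(2m-1)!!}{\prod_vk_v!}\ \mathbb P_{(k_v)}(\text{simple}). \tag{8}$$
Without the last factor, these weights describe independent truncated Poisson variables of mean $2m/n$, conditioned to have sum $2m$. The conditioning event has probability $\Theta(n^{-1/2})$, by the local limit theorem.

Chebyshev's inequality now shows that, even after conditioning, the empirical law tends in probability to that of $X_\lambda$, and a.a.s. $\sum_v2^{k_v}\le Kn$ for a constant $K$. By (1), restoring the last factor in (8) preserves these statements. Theorem 1 gives the following.

**Proposition 13.** If $2m/n$ tends to a finite limit that is at least $2d$, then a uniform graph with $n$ vertices, $m$ edges and minimum degree at least $d+1$ a.a.s. has rank $\min\{m,dn-D\}$.

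This contains the first assertion of Theorem 3.

We use the following facts about the core $C_M$ of $G_M$ ([PSW, JL]; see also [GP, §2.2]).

* Given its vertex set and edge count, $C_M$ is uniform subject to having minimum degree at least $d+1$.
* There is $\gamma_d<c_d$ such that, if $2M/N\to c>\gamma_d$, then a.a.s. $C_M$ has $(\pi_{d+1}(\lambda(c))+o(1))N$ vertices and average degree $\mathbb EX_{\lambda(c)}+o(1)$.
* Both $\lambda(c)$ and $\mathbb EX_{\lambda(c)}$ increase strictly for $c>\gamma_d$, and $\lambda(c_d)=\lambda_*$.

**Proof of Theorem 4(a).** Fix $\gamma_d<c_-<c_d<c_+$. Put $M_\pm=\lfloor c_\pm N/2\rfloor$ and $x_M=e(C_M)-d\,v(C_M)+D$. For some $\delta>0$, a.a.s.
$$v(C_{M_-})\ge\delta N,\qquad x_{M_-}<0<x_{M_+}.$$
A rigid graph on $h\ge4$ vertices has at least $2h-3\ge5h/4$ edges. By the first-moment bound as in (G1), we may also assume that every such subgraph of $G_{M_+}$ has at least $\delta N$ vertices.

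The core $C_M$ is obtained from $C_{M+1}$ by deleting at most one edge and then vertices of degree at most $d$. Thus $x_{M+1}\le x_M+1$. So the first time $\tau'\ge M_-$ with $x_{\tau'}\ge0$ a.a.s. satisfies $\tau'\le M_+$ and $x_{\tau'}=0$.

Call $M\le M_+$ a *visit* if $v(C_M)\ge\delta N$ and $x_M=0$. Call the visit *rigid* if $C_M$ is rigid, or equivalently independent. By Proposition 13, uniformly in $M$,
$$\mathbb P(M\text{ is a non-rigid visit})\le o(1)\cdot\mathbb P(M\text{ is a rigid visit}).$$
After a rigid visit, the next edge falls inside $C_M$ with probability at least $\delta^2/2$. It then creates a circuit that lies in all later cores, so no later visit is rigid. The expected number of rigid visits is therefore at most $2/\delta^2$. Summing over $M$, a.a.s. there is no non-rigid visit. So $C_{\tau'}$ is minimally rigid, and $G_{\tau'}$ is independent by (R1).

Let $\sigma$ be the first time at which there is a rigid subgraph on at least four vertices. Suppose that $\sigma<\min\{\tau',M_+\}$ and that this subgraph has at least $\delta N$ vertices. This event is determined at time $\sigma$. Given it, $G_{\sigma+1}\subseteq G_{\tau'}$ is dependent with probability at least $\delta^2/2$. The event therefore has probability $o(1)$, and a.a.s. $\sigma=\tau'$.

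Finally, $\tau\le\tau'$, so $C_\tau$ is independent and hence rigid. Thus $\sigma\le\tau\le\tau'$, and the three times coincide. Since $c_\pm$ were arbitrary, $\tau=(c_d/2+o(1))N$. ∎

**Proof of Theorem 4(b).** The core is a.a.s. rigid, by (a) or by Proposition 13. Hence so is the extended core. A.a.s. no four vertices span five edges.

Take a rigid subgraph on at least four vertices, and repeatedly delete vertices of degree at most $d$. By (R1) it stays rigid, so it cannot shrink to four vertices. The deletions therefore stop at a nonempty subgraph of the core. By rigidity, each deleted vertex had degree exactly $d$. The original subgraph thus lies in the extended core. ∎

## 7. Global rigidity

We use three known results, for graphs on at least $d+2$ vertices.

* If $G-v$ is rigid for all $v$, then $G$ is globally rigid [T].
* Suppose that $\deg v\ge d+1$ and $G-v$ is rigid. If $G-v$ becomes globally rigid after completing $N(v)$ to a clique, then $G$ is globally rigid [T, Lemma 4.1].
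* A globally rigid graph stays rigid after deleting any edge [He].

Let $G$ have minimum degree at least $d+1$. Form $G^+$ by completing $N_G(v)$ to a clique for every $v$ such that $G-v$ is rigid. Then
$$G^+-w\text{ is rigid for all }w\quad\Longrightarrow\quad G\text{ is globally rigid}. \tag{9}$$
To see this, complete the current neighbourhoods of these vertices one at a time. The final graph contains $G^+$, so it is globally rigid by the first result. Deleting a vertex whose neighbourhood is a clique preserves global rigidity, because any realization with the same edge lengths extends to that vertex. The second result therefore lets us undo the completions one at a time.

**Lemma 14.** Let $H$ be a rigid graph with $n$ vertices and maximum degree $O(\log n)$, and fix $\delta>0$. Perform at least $\log^2n$ steps, each adding at most one edge. Suppose that at each step every missing edge is chosen with conditional probability $\Omega(n^{-2})$. Then a.a.s., for every $w$, the resulting graph minus $w$ has a linked set of size at least $(1-\delta)n$.

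*Proof.* Fix $w$. Initially $f(H-w)\le\deg w=O(\log n)$. Suppose that the current graph minus $w$ has no such linked set. By (R2), a random $(d+1)$-set then fails to be linked with probability at least $\delta-o(1)$. So $\Omega(n^2)$ pairs are not linked, and the next step raises the rank with probability $\Omega(1)$. The rank can rise only $O(\log n)$ times. Chernoff's bound and a union bound over $w$ finish the proof. ∎

**Proof of Theorem 2.** For $k>2d$, the random $k$-regular graph is contiguous to the edge-disjoint union of random $2d$-regular and $(k-2d)$-regular graphs [Wo, §4]. Both properties are increasing, so we may take $k=2d$.

By Theorem 1, $G$ is a.a.s. rigid. For fixed $v$, given $N(v)$, the graph $G-v$ is uniform with its degree sequence. Its degrees are at least $2d-1\ge d+1$, and it has $d(n-1)-d\ge d(n-1)-D$ edges. So $G-v$ is rigid with probability $1-O(n^{-1/5})$.

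Put $t=\lceil\log^2n\rceil$. Generate the configuration on $n$ vertices from one on $n-t$ vertices by $dt$ inverse splices. A.a.s. these use disjoint original edges avoiding $Z$, in which case one configuration is simple exactly when the other is. By (1), we can therefore couple $G$ with a random $2d$-regular graph $H$ on $n-t$ vertices, so that a.a.s. $G$ arises from $H$ by $t$ $d$-extensions on independent uniform oriented edges.

A.a.s. $H$ is rigid, and $G-v$ is rigid for each of the $t$ new vertices. Then $G^+$ contains $H$ and the pair $a_1a_2$ from each extension. These pairs are independent and uniform. By Lemma 14, a.a.s. every $G^+-w$ has a linked set of size at least $(1-\varepsilon/2)n$.

Also $G$ is a.a.s. good, and it has no vertex of degree $d+1$. Lemma 10 shows that every $G^+-w$ is rigid. Now apply (9). ∎

**Proof of Theorem 4(c).** We first show that a.a.s. the core $C$ is globally rigid if and only if it has no thin cycle.

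The vertex set $S$ of a thin cycle meets at most $d|S|$ edges. After deleting one of them there is a nonzero flex supported on $S$. This flex is nontrivial, since it vanishes on the linearly many vertices of degree greater than $d+1$. By [He], $C$ is not globally rigid.

For the converse, note that $C$ is a.a.s. good. Condition on the number of edges of the random graph, and expose the last $\lceil\log^2N\rceil$ edges separately. The core before these edges is a.a.s. rigid and contains all but $o(N)$ vertices of $C$. By Lemma 14, a.a.s. every $C-w$ has a linked set large enough for Lemma 10.

Suppose that there is no thin cycle. If $C-w$ is not rigid, then case (ii) of Lemma 10 holds, and so $\deg w>d+1$. In particular, $C^+$ completes the neighbourhood of every vertex of degree $d+1$.

For such a $w$, write the cycle in case (ii) as $wv_1\dots v_h$. The vertices $v_1,v_2$ have no common neighbour in $A$, since adding it to the cycle would violate (G2). So in $C^+$, the vertex $v_2$ has at least $2d-2\ge d$ neighbours in $A$. By (R2) we can add $v_2$ to the linked set, and then the other $v_i$ one at a time. Thus $C^+-w$ is rigid for every $w$, and (9) applies.

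In the configuration model, the usual factorial-moment calculation shows that the numbers of thin and non-thin cycles of each fixed length $l\ge1$ converge jointly to independent Poisson variables. For thin cycles the mean is $\theta^l/(2l)$. The expected number of thin $l$-cycles is at most $(\theta+o(1))^l$, uniformly in $l$. Conditioning on simplicity, the probability of no thin cycle tends to
$$\exp\Big(-\sum_{l\ge3}\frac{\theta^l}{2l}\Big)=\sqrt{1-\theta}\,e^{\theta/2+\theta^2/4}.$$

Finally, fix $\delta>0$ and $L\ge3$. Let $\mathcal E$ be the increasing event that there is a globally rigid subgraph on at least $(\pi_{d+1}(\lambda(c))-\delta)N$ vertices. Let $\mathcal F$ be the decreasing event that the core has girth greater than $L$. The probability of $\mathcal F$ is bounded away from zero. Harris's inequality and the Poisson limit give
$$\mathbb P(\mathcal E)\ge\mathbb P(\mathcal E\mid\mathcal F)\ge\exp\Big(-\sum_{l>L}\frac{\theta^l}{2l}\Big)-o(1).$$
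Let $L\to\infty$. A globally rigid graph on at least $d+2$ vertices has minimum degree at least $d+1$, so the subgraph lies in the core. ∎

## 8. Counting minimally rigid graphs

We complete the proof of Theorem 3. Put $\lambda=\lambda_*$ and $\alpha=\lambda/(2d)$, and take $\theta,\nu$ from (7). Thus $\theta=d(1-\alpha)<1$.

By the core–mantle decomposition of [GP], the number of minimally rigid graphs on $[n]$ whose core has $h>0$ vertices is
$$T_h=\binom nh\,U_h\,V_{n,h}.$$
Here $U_h$ counts minimally rigid graphs on $[h]$ with minimum degree at least $d+1$. The factor $V_{n,h}$ counts acyclic digraphs on $[n]$ in which $1,\dots,h$ are sinks and all other vertices have out-degree $d$.

By [GP, Corollary 1.4], for every fixed $\delta>0$, a fraction $1-o(1)$ of minimally rigid graphs have $|h/n-\alpha|\le\delta$. We take $\delta$ small, restrict to this range, and write $x=h/n$.

**Cores.** By Proposition 13, $U_h$ is asymptotic to the number of all graphs on $[h]$ with $m=dh-D$ edges and minimum degree at least $d+1$. As in [PW], summing (8) and using (1), (7) and the local limit theorem gives
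$$U_h\sim(2m-1)!!\ \frac{(e^\lambda\pi_{d+1}(\lambda))^h}{\lambda^{2m}}\cdot\frac{e^{-\nu/2-\nu^2/4}}{\sqrt{4\pi d(1-\theta)h}}.$$
We have
$$(2m-1)!!\sim\sqrt2\,(2dh/e)^{dh}(2dh)^{-D},\qquad e^\lambda\pi_{d+1}(\lambda)=\frac{\lambda^d\alpha}{d!\,(1-\alpha)}.$$
Hence
$$U_h\sim\Big(\frac{\lambda^2}{2d}\Big)^{D}\frac{e^{-\nu/2-\nu^2/4}}{\sqrt{2\pi d(1-\theta)}}\ b^h\,h^{dh-D-1/2},\qquad b=\frac{e^{-d}}{d!\,\alpha^{d-1}(1-\alpha)}.$$

**Mantles.** Let each non-sink choose a uniform $d$-subset of $[n]$ as its out-neighbours, allowing loops. The expected number of directed $l$-cycles is
$$\frac{(n-h)(n-h-1)\cdots(n-h-l+1)}{l}\Big(\frac dn\Big)^l\le\frac{(d(1-x))^l}{l},$$
with asymptotic equality for fixed $l$. By factorial moments, the counts for fixed lengths are asymptotically independent and Poisson. Since $d(1-x)$ is bounded away from $1$, long cycles are negligible. The probability of no cycle is therefore $1-d(1-x)+o(1)$. Uniformly in our range,
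$$V_{n,h}\sim(1-d(1-x))\binom nd^{n-h}\sim(1-d(1-x))\,e^{-(1-x)\binom d2}\Big(\frac{n^d}{d!}\Big)^{n-h}.$$

**Summation.** Stirling's formula gives, uniformly,
$$T_h=(B(x)+o(1))\,n^{dn-D-1}e^{n\psi(x)},$$
where
$$\psi(x)=x\log b+(d-1)x\log x-(1-x)\log\big(d!\,(1-x)\big),$$
and $B$ is continuous with
$$B(\alpha)=\frac{\lambda^D}{\sqrt{\pi\lambda}}\ e^{-\nu/2-\nu^2/4-(d-1)\theta/2}\sqrt{\frac{1-\theta}{2\pi\alpha(1-\alpha)}}.$$
Direct substitution gives
$$\psi(\alpha)=\log\kappa_d,\qquad\psi'(\alpha)=0,\qquad\psi''(\alpha)=-\frac{1-\theta}{\alpha(1-\alpha)}<0.$$
Laplace's method now yields
$$\sum_hT_h\sim\frac{\lambda^D}{\sqrt{\pi\lambda}}\ e^{-\nu/2-\nu^2/4-(d-1)\theta/2}\ \kappa_d^{\,n}\,n^{dn-D-1/2}.$$
Finally, by (7),
$$\frac\nu2+\frac{\nu^2}4+\frac{(d-1)\theta}2=\frac{3d^2}4+\frac\lambda2+\frac{\lambda^2}{16}.$$
This proves Theorem 3. ∎
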